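\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Nrd}{Nrd}
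\DeclareMathOperator{\dens}{dens}

\title{Equidistribution of Individual Torus Orbits along Hecke Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be the compact quotient of $\SL_d(\R)$ attached to a division algebra of degree $d\ge3$. We prove that every multiplicative sequence of minuscule Hecke translates of a periodic torus orbit equidistributes in $X$ along a set of indices of natural density one. For prime $d$ the translates may be of any type of polynomial height. On $\SL_d(\Z)\backslash\SL_d(\R)$ the same holds up to escape of mass.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{History of the Problem}
Duke's theorem \cite{Duke} says that the closed geodesics of a large discriminant, taken together, equidistribute on the modular surface. Much less is known about a single orbit, especially in higher rank. We begin with some notation.

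Let $d\ge 3$. Let $B$ be either $M_d(\Q)$ or a central division algebra of degree $d$ over $\Q$ with $B\otimes\R=M_d(\R)$. Fix a maximal order $\cO\subset B$ and put
$$
G=\PGL_d(\R),\qquad \Gamma=\cO^\times/\{\pm1\},\qquad X=\Gamma\backslash G=\cO^1\backslash \SL_d(\R),
$$
where $\cO^1$ consists of the units of reduced norm one. We represent elements of $G$ by matrices of determinant $\pm1$. The space $X$ carries a Haar probability measure $m_X$, and it is compact exactly when $B$ is a division algebra. Let $A\subset G$ be the positive diagonal subgroup. A compact $A$-orbit is called a \textbf{periodic torus orbit}. It has a volume, a discriminant, and a unique $A$-invariant probability measure.

\begin{conjecture}[Einsiedler--Lindenstrauss--Michel--Venkatesh \cite{ELMV1}]\label{conj}
Let $\rho>0$, and let $Y_i\subset X$ be periodic torus orbits with $\vol(Y_i)\ge\disc(Y_i)^\rho$. Then every weak limit of their probability measures is algebraic.
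\end{conjecture}

The same authors proved that such limits have positive entropy when $X$ is compact and the discriminants tend to infinity. For a division algebra of prime degree, it follows that each limit dominates a positive multiple of $m_X$. This leaves the rest of the mass undetermined, because a measure of positive entropy may have components of zero entropy. In \cite{ELMV3} they proved equidistribution on $\SL_3(\Z)\backslash\SL_3(\R)$ for whole packets of orbits. Arbitrary sequences of individual orbits can behave badly, see Solan and Yifrach \cite{SY}.

A basic source of individual orbits is to fix one orbit and choose a Hecke neighbour of it for each $n$. In rank one this amounts to studying the multiples $n\alpha$ of a quadratic irrational. There, Aka and Shapira \cite{AS} proved equidistribution when the prime factors of $n$ lie in a fixed finite set. Aka \cite{Aka} treated a density one set of $n$ under the generalized Riemann hypothesis. Aka and Gonen Cohen \cite{AG} recently used the rigidity theorems of Lindenstrauss \cite{L1,L2} to study Hecke neighbours, and obtained a positive lower density statement for patterns in the continued fraction of $n\alpha$.

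In this paper we solve the density one problem in higher rank for division algebras, unconditionally. To state the result, let $\bG=\PGL_1(B)$, let $\Ad_f$ be the ring of finite adeles, and let $K=\prod_pK_p$ be the image of $\widehat\cO^\times$ in $\bG(\Ad_f)$. By Eichler's theorem, $\bG(\Ad)=\bG(\Q)GK$. We therefore have a proper $G$-equivariant map
$$
\pi:\XX=\bG(\Q)\backslash\bG(\Ad)\longrightarrow \XX/K=X.
$$
The \textbf{height} $\hgt(\tau)$ of $\tau\in\bG(\Ad_f)$ is the least integer $j\ge1$ such that $\tau$ has a lift $\tilde\tau\in\widehat\cO$ with $j\tilde\tau^{-1}\in\widehat\cO$. It is submultiplicative, invariant under inversion, and equal to $1$ on $K$.

Fix $\kappa\ge1$ and a positive integer $Q$ divisible by all primes that ramify in $B$. For $p\nmid Q$ identify $\cO_p$ with $M_d(\Z_p)$. Let $\cN$ be the set of positive integers prime to $Q$. A \textbf{Hecke sequence} is a map $\theta:\cN\to\bG(\Ad_f)$ with the following properties.
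\begin{enumerate}
\item[(H1)] $\theta(p^k)\in\bG(\Q_p)$, and $\theta(n)=\prod_{p^k\| n}\theta(p^k)$.
\item[(H2)] The cosets $\theta(n)K$ are distinct, and $\hgt(\theta(n))\le n^\kappa$.
\item[(H3)] If $d$ is composite, each $\theta(p)$ is minuscule of the form $\theta(p)\in K_p\diag(p,1,\dots,1)^{\pm1}K_p$.
\end{enumerate}
The simplest example is $\theta(p^k)=\diag(p^k,1,\dots,1)$. Given a measure $\nu$ on $\XX$, we write $\nu_n$ for its image under $x\mapsto\pi(x\theta(n))$.

\begin{theorem}\label{thm:main}
Let $f\in C_c(X)$ satisfy $\int f\,dm_X=0$. Then
\begin{equation}\label{eq:main}
\frac1N\sum_{n\in\cN,\ n\le N}\left|\int_X f\,d\nu_n\right|\longrightarrow0\qquad\text{as }N\to\infty,
\end{equation}
uniformly over all $A$-invariant probability measures $\nu$ on $\XX$ and all Hecke sequences $\theta$.
\end{theorem}

Suppose that $\pi(x)A$ is periodic. Then so is $Y_n=\pi(x\theta(n))A$, since $x\mapsto\pi(x\theta(n))$ factors through a finite cover of $X$.

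\begin{corollary}\label{cor:orbits}
Let $\pi(x)A$ be periodic and let $\theta$ be a Hecke sequence. There is a set $\cN'\subset\cN$ of relative natural density one such that every weak limit of the probability measures on $Y_n$, as $n\to\infty$ in $\cN'$, is a multiple of $m_X$. If $B$ is a division algebra, the orbits $Y_n$ with $n\in\cN'$ equidistribute in $X$.
\end{corollary}

Thus, for division algebras, the conclusion of Conjecture \ref{conj} holds along almost all of every Hecke sequence. No hypothesis on volumes is needed, and intermediate algebraic measures do not occur even for composite $d$.

\begin{remark}\label{rem:lattices}
Let $B=M_d(\Q)$, and identify $\Gamma g$ with the lattice spanned by the rows $\omega_1,\dots,\omega_d$ of $g$, up to scaling. If $x=\bG(\Q)(g,1)$ and $\theta(p^k)=\diag(p^{-ke_1},\dots,p^{-ke_d})$, then $\pi(x\theta(n))$ is the lattice $\bigoplus_i n^{e_i}\Z\omega_i$. So Corollary \ref{cor:orbits} applies to the orders $\Z+n\cO_F$ of a totally real field $F=\Q(\alpha)$ of degree $d$. For prime $d$ and integral $\alpha$ it also applies to the orders $\Z[n\alpha]$.
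\end{remark}

\begin{remark}
We do not prove Conjecture \ref{conj} for general sequences of orbits. When $B=M_d(\Q)$ we do not exclude escape of mass, even total escape. Our argument gives no rate in \eqref{eq:main}. Exceptional indices do occur in Corollary \ref{cor:orbits}, and there can be $\gg N/\log N$ of them up to $N$, see Appendix \ref{app:B}.
\end{remark}

Escape of mass does no harm in the following application, which is proved in Appendix \ref{app:A}.

\begin{corollary}\label{cor:forms}
Let $\eps>0$ and $N\ge N_0(d,\eps)$. Let $\ell_1,\dots,\ell_d$ be any real linear forms in $d$ variables with determinant one. For all but at most $\eps N$ integers $n\le N$, there is a nonzero $v\in\Z^d$ with
$$
n\mid v_1\qquad\text{and}\qquad|\ell_1(v)\cdots\ell_d(v)|\le\eps n.
$$
\end{corollary}

\subsection{Theorem \ref{thm:main}: Sketch of Proof}
Equidistribution of Hecke points does not apply, since we use only one neighbour for each $n$. Nor are the intervals $[1,N]$ almost invariant under multiplication, so their averages have no evident extra invariance. Instead we show that a Hecke sequence cannot concentrate on certain small sets, and then apply the following theorem.

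\begin{theorem}[Einsiedler--Katok--Lindenstrauss]\label{thm:EKL}
Let $\mu$ be an $A$-invariant and ergodic probability measure on $X$ for which some element of $A$ has positive entropy. Then $\mu$ is algebraic. That is, it is the $L$-invariant probability measure on a closed orbit of a closed connected subgroup $L\supset A$.
\end{theorem}

This is \cite[Theorem 1.3]{EKL} for $B=M_d(\Q)$. For division algebras see \cite{ELMV1} and \cite{AnS}.

We now describe the small sets. For $M,T\ge1$ put
$$
\cD(M,T)=\left\{\xi\in M_d(\R):\ |\xi_{ii}|\le2M\text{ for all }i,\ \ |\xi_{ij}|\le Me^{-T}\text{ for }i\ne j\right\}.
$$
A set $E\subset X$ is \textbf{$T$-thin} if any $y,y'\in E$ satisfy $y'=yh$ for some $h\in\cD(1,T)$ of determinant $\pm1$. For $I\subset\{1,\dots,d\}$, let $c_{I,T}\in A$ be the class of the diagonal matrix with entries $e^{T/2}$ in the positions $I$ and $1$ elsewhere. For a compact set $\Omega\subset X$ put
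$$
\Omega_T=\{y\in X:\ yc_{I,T}\in\Omega\text{ for all }I\}\subset\Omega .
$$
Finally, for $\gamma_0\in\cO$ and a diagonal matrix $\delta$ put
$$
Z(\gamma_0,\delta)=\{\Gamma g:\ g^{-1}\gamma_0g=\delta\}.
$$
Only countably many of these sets are nonempty. The next two lemmas are proved in \S\ref{sec:prelim}. Throughout, $a\in A$ is the class of $\diag(e,e^2,\dots,e^d)$.

\begin{lemma}\label{lem:cover}
Let $\mu$ be an $A$-invariant probability measure on $X$ with $h_\mu(a)=0$. There is a compact set $\Omega$ with the following property. For every $\eps>0$ and all large integers $T$, there are at most $e^{\eps T}$ open $T$-thin subsets of $\Omega_T$ whose union has measure at least $1/2$.
\end{lemma}

\begin{lemma}\label{lem:closed}
Every algebraic measure other than $m_X$ is supported on a set $Z(\gamma_0,\delta)$ for which $\Q[\gamma_0]$ is a field different from $\Q$.
\end{lemma}

For $E\subset X$ define
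$$
\dens(E)=\limsup_{N\to\infty}\ \sup_{x,\theta}\ \frac1N\#\{n\in\cN:\ n\le N,\ \pi(x\theta(n))\in E\},
$$
where $x$ runs over $\XX$ and $\theta$ over all Hecke sequences. Our two main estimates are as follows.

\begin{theorem}\label{thm:thin}
For every $\eta>0$ there is $\eps>0$ with the following property. For each compact $\Omega\subset X$ there are arbitrarily large integers $T$ such that $\dens(E)\le\eta$ whenever $E\subset\Omega_T$ is a union of at most $e^{\eps T}$ sets that are $T$-thin.
\end{theorem}

\begin{theorem}\label{thm:closed}
Suppose that $\Q[\gamma_0]$ is a field different from $\Q$. For every $\eta>0$, each relatively compact subset of $Z(\gamma_0,\delta)$ lies in an open set $E$ with $\dens(E)\le\eta$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $f$ is real. Suppose that \eqref{eq:main} fails. After replacing $f$ by $-f$ if necessary, we find $N_j\to\infty$, invariant measures $\nu^{(j)}$, Hecke sequences $\theta_j$, and sets $S_j\subset\cN\cap[1,N_j]$ such that the measures
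$$
\mu_j=\frac1{N_j}\sum_{n\in S_j}\nu^{(j)}_n
$$
satisfy $\inf_j\int f\,d\mu_j>0$. Let $\mu$ be a weak limit of the $\mu_j$. It is $A$-invariant, has mass at most one, and satisfies $\int f\,d\mu>0$. Integrating the definition of $\dens$ against $\nu^{(j)}$ gives
\begin{equation}\label{eq:open}
\mu(E)\le\dens(E)\qquad\text{for every open }E\subset X.
\end{equation}

Decompose $\mu$ into $A$-ergodic components, and let $\mu_0$ be the part coming from components on which $a$ has zero entropy. Suppose that $\mu_0$ has mass $s>0$. Since entropy is the integral of the entropies of the components, Lemma \ref{lem:cover} applies to $\mu_0/s$. Together with Theorem \ref{thm:thin} for $\eta=s/4$, it gives an open set $E$ with $\mu(E)\ge s/2$ and $\dens(E)\le s/4$. This contradicts \eqref{eq:open}. Hence $\mu_0=0$, and almost every component is algebraic by Theorem \ref{thm:EKL}.

By Theorem \ref{thm:closed} and \eqref{eq:open}, each of the countably many sets in Lemma \ref{lem:closed} is $\mu$-null. So $\mu$ is a multiple of $m_X$ and $\int f\,d\mu=0$, a contradiction.
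\end{proof}

To prove Theorem \ref{thm:thin} we factor $n$ at two scales, both adapted to $T$. Varying the smallest factor produces two indices in the same thin set, and hence a number field of small discriminant. At the larger scale, all such coincidences commute with this field. The splitting of primes in the field then imposes a sieve condition on $n$. The use of commuting returns and nonsplit primes comes from the entropy bounds for Hecke eigenfunctions of Bourgain and Lindenstrauss \cite{BL}, which Silberman and Venkatesh \cite{SV} extended to division algebras. Here the factorization of typical integers takes the place of the eigenfunction relation.

Section \ref{sec:prelim} contains the geometric lemmas, and \S\ref{sec:returns} constructs the return elements. The factorization and the sieve are set up in \S\ref{sec:sieve}. Theorems \ref{thm:thin} and \ref{thm:closed} are proved in \S\ref{sec:thin} and \S\ref{sec:closed}. Implied constants depend only on $d$ and $\kappa$ unless indicated, and $\|\cdot\|$ is the largest absolute value of a matrix entry.

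\section{Preliminaries}\label{sec:prelim}

\subsection{Nearly Diagonal Elements}
For $y=\Gamma g$, the ring $\cO_y=g^{-1}\cO g$ is a lattice in $M_d(\R)$ that depends only on $y$. If $y$ lies in a compact set $\Omega$, then
\begin{equation}\label{eq:lattice}
\|\xi\|\gg_\Omega1\ \text{ for }0\ne\xi\in\cO_y,\qquad\text{and $\cO_y$ has a basis of elements of norm $\ll_\Omega1$.}
\end{equation}

\begin{lemma}\label{lem:diag}
There is $c=c(\Omega)>0$ such that the following holds for $y\in\Omega_T$ and $M^{2d}\le ce^{T/2}$. The elements of $\cO_y\cap\cD(M,T)$ commute with one another, and each has an irreducible minimal polynomial over $\Q$.
\end{lemma}

\begin{proof}
If $\xi,\xi'$ are two such elements, then $\|\xi\xi'-\xi'\xi\|\ll M^2e^{-T}$. So they commute by \eqref{eq:lattice}.

The minimal polynomial of $\xi$ is monic and integral, has degree at most $d$, and has roots of size $O(M)$. Suppose that it is a product $\varphi\psi$ of nonconstant monic integral polynomials. Then $\alpha=\varphi(\xi)$ and $\beta=\psi(\xi)$ are nonzero elements of $\cO_y\cap\cD(O(M^d),T)$ with $\alpha\beta=0$. The diagonal entries of the last equation give
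$$
\min(|\alpha_{ii}|,|\beta_{ii}|)\ll M^de^{-T}.
$$
Let $I=\{i:|\alpha_{ii}|\ge|\beta_{ii}|\}$. The rows of $\alpha$ outside $I$ and the columns of $\beta$ in $I$ then have size $O(M^de^{-T})$.

Since $\alpha M_d(\R)\beta\ne0$, some member $\tau$ of the basis in \eqref{eq:lattice} has $\zeta=\alpha\tau\beta\ne0$. We have $\zeta_{ij}\ll_\Omega M^{2d}$ when $i\in I$ and $j\notin I$, and $\zeta_{ij}\ll_\Omega M^{2d}e^{-T}$ otherwise. Therefore
$$
\|c_{I,T}^{-1}\,\zeta\, c_{I,T}\|\ll_\Omega M^{2d}e^{-T/2}.
$$
For small $c$ this contradicts \eqref{eq:lattice} at the point $yc_{I,T}\in\Omega$.
\end{proof}

\subsection{Measures of Zero Entropy}
The following covering argument is standard, compare \cite{ELMV2}.

\begin{proof}[Proof of Lemma \ref{lem:cover}]
Choose a compact set $\Omega$ whose interior has measure at least $1-2^{-d}/10$. By invariance, the interior of $\Omega_T$ has measure at least $9/10$.

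Give $G$ a left-invariant Riemannian metric and $X$ the quotient metric. Right multiplication by $a^{\pm1}$ is $\lambda$-Lipschitz for some $\lambda\ge1$. There is a constant $C$ such that, for every $r\le1$, each subset of $G$ of diameter at most $\lambda r$ splits into at most $C$ sets of diameter at most $r$.

Choose $\sigma\in(0,1/10)$ with $C^{30\sigma}\le e^{\eps/2}$, and a compact set $\Omega'$ of measure at least $1-\sigma$. Choose $r>0$ so small that $G\to X$ is an isometry on each set of diameter at most $\lambda r$ lying over $\Omega'$, and that every element within distance $r$ of the identity is represented by a matrix $h$ with $\|h-1\|\le1/2$. Partition $X$ into $X\setminus\Omega'$ and finitely many subsets of $\Omega'$ of diameter at most $r$. The \emph{name} of $y$ is the list of parts containing $ya^t$ for the integers $|t|\le T$. Call $t$ \emph{bad} if $ya^t\notin\Omega'$.

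The entropy of the name is $o(T)$. By Markov's inequality, $e^{o(T)}$ names account for measure at least $9/10$. Also by Markov's inequality, the points with at most $30\sigma T$ bad times have measure at least $9/10$. So a set of measure at least $7/10$ is covered by $e^{o(T)}$ names, each having at most $30\sigma T$ bad times and having $0$ as a good time.

Fix one of these names, and lift its points to a fixed compact subset of $G$. Split the lift into $O_{\Omega',r}(1)$ pieces $S$ of diameter at most $r$. We refine these pieces for $t=1,\dots,T$ and then for $t=-1,\dots,-T$, so that $Sa^t$ has diameter at most $r$. At each step $Sa^t$ starts with diameter at most $\lambda r$. If $t$ is good, then $Sa^t$ maps isometrically into one part of diameter at most $r$, and no refinement is needed. If $t$ is bad, we split $S$ into at most $C$ pieces. Over all the names we obtain at most $e^{o(T)}C^{30\sigma T}\le e^{\eps T}$ pieces.

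If $g,g'$ lie in one piece, then $h=g^{-1}g'$ satisfies $\|a^{-t}ha^t-1\|\le1/2$ for $|t|\le T$. Hence $|h_{ii}|\le3/2$, and $|h_{ij}|\le e^{-T}/2$ for $i\ne j$. A small open neighbourhood of the piece therefore has $T$-thin image in $X$. Intersecting these images with the interior of $\Omega_T$ leaves measure at least $6/10$.
\end{proof}

\subsection{Intermediate Closed Orbits}
These orbits are described by Lindenstrauss and Weiss \cite{LW}. We include a proof of the part that we need.

\begin{proof}[Proof of Lemma \ref{lem:closed}]
We work in $\SL_d(\R)$. Let the measure live on $\cO^1gL$, where $L\ne\SL_d(\R)$. The Lie algebra $\mathfrak l$ of $L$ is spanned by that of $A$ and by some matrix units $E_{ij}$. Write $i\preceq j$ if $i=j$ or $E_{ij}\in\mathfrak l$. This relation is transitive. As $L$ contains a lattice, it is unimodular, so $\sum_{i\preceq j}(t_j-t_i)=0$ for all $t\in\R^d$. For $t_i=\#\{k:k\preceq i\}$ each term is nonnegative, and it vanishes only if $j\preceq i$. Thus $\preceq$ is an equivalence relation, and $L$ spans an algebra $W$ of block diagonal matrices with at least two blocks.

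Let $V\subset W$ be the real span of $\Gamma_L=L\cap g^{-1}\cO^1g$. The map $l\mapsto Vl$ pushes the invariant measure on $\Gamma_L\backslash L$ to an $L$-invariant probability measure on a Grassmannian, whose support contains $V$. Under a unipotent or positive diagonal one-parameter group, every orbit in the Grassmannian converges to a fixed point. By Poincar\'e recurrence, each such subgroup of $L$ fixes $V$. These subgroups generate $L$, so $V=W$.

It follows that $gWg^{-1}$ is spanned by elements of $B$, and so is its centre. The centre has dimension at least two, so it contains a non-scalar $\gamma_0\in\cO$. The matrix $\delta=g^{-1}\gamma_0g$ is diagonal and commutes with $L$. Hence the orbit lies in $Z(\gamma_0,\delta)$.

If $\Omega$ has measure greater than $1-2^{-d}$, then for every $T$ the set $\Omega_T$ contains a point $y$ of the orbit, and $\delta\in\cO_y$. Lemma \ref{lem:diag}, with $M$ fixed and $T$ large, shows that $\Q[\gamma_0]$ is a field.
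\end{proof}

\section{Construction of Return Elements}\label{sec:returns}

\subsection{Setup}\label{sec:setup}
Let $z\in\XX$ and $Y\ge1$, and fix $b_*\in\cN\cap[1,Y]$. Write $z\theta(b_*)=\bG(\Q)(g,k)$ with $g\in G$ and $k\in K$. For $b\in\cN\cap[1,Y]$ put $\omega(b)=k\theta(b_*)^{-1}\theta(b)$. Then
\begin{equation}\label{eq:omega}
z\theta(b)=\bG(\Q)(g,\omega(b)),\qquad \hgt(\omega(b))\le Y^{2\kappa}.
\end{equation}

\subsection{Returns to a Thin Set}

\begin{lemma}\label{lem:return}
Suppose that $b\ne b'$ and that $\pi(z\theta(b))$ and $\pi(z\theta(b'))$ lie in one $T$-thin set. Then there is a non-scalar $\gamma\in\cO\cap B^\times$ with
\begin{equation}\label{eq:return}
g^{-1}\gamma g\in\cD(Y^{4\kappa},T),\qquad\gamma\,\omega(b')K=\omega(b)K.
\end{equation}
Suppose further that $b=b_0c$ and $b'=b_0'c$, where $b_0,b_0'\le w$ are prime to $c$. Then some nonzero rational multiple of $\gamma$ is integral over $\Z$ and has eigenvalues of size $O(w^{2\kappa})$.
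\end{lemma}

\begin{proof}
By hypothesis there are $\bar\gamma\in\bG(\Q)$, $k'\in K$, and $h\in\cD(1,T)$ of determinant $\pm1$ such that
$$
\bar\gamma\,(g,\omega(b'))=(gh,\omega(b)k').
$$
By (H2), $\bar\gamma\ne1$. Let $\tau\in\bG(\Ad_f)$ and put $j=\hgt(\tau^{-1}\bar\gamma\tau)$. Since $\Ad_f^\times=\Q^\times\widehat\Z^\times$, the element $\bar\gamma$ has a lift $\gamma_\tau\in B^\times$ for which $\tau^{-1}\gamma_\tau\tau$ and $j\tau^{-1}\gamma_\tau^{-1}\tau$ both lie in $\widehat\cO$. The reduced characteristic polynomial of $\gamma_\tau$ is then integral, and $\Nrd\gamma_\tau$ divides $j^d$. Hence
$$
g^{-1}\gamma_\tau g=\pm|\Nrd\gamma_\tau|^{1/d}h\in\cD(j,T).
$$
For $\tau=1$ we have $j\le Y^{4\kappa}$ by \eqref{eq:omega}, which gives \eqref{eq:return}. For $\tau=\omega(b)$ we have
$$
\tau^{-1}\bar\gamma\tau=k'\theta(b')^{-1}\theta(b)=k'\theta(b_0')^{-1}\theta(b_0).
$$
So $j\le w^{2\kappa}$, which gives the second assertion.
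\end{proof}

\subsection{Obstructing Primes}
Let $F\ne\Q$ be a subfield of $B$. Its degree divides $d$. If $d$ is prime, call $p$ \textbf{obstructing} for $F$ when $p$ is inert in $F$. If $d$ is composite, call $p$ obstructing when $F$ has no prime ideal of norm $p$. We write $\disc\gamma$ for the discriminant of the minimal polynomial of $\gamma$.

Suppose that $F=\Q[\gamma_1]$ with $\gamma_1\in\cO$. We say that $b$ is \textbf{stable at $p$} if $\omega(b)_p^{-1}\gamma_1\omega(b)_p\in\cO_p$.

\begin{lemma}\label{lem:stable}
Let $p\nmid Qb_*\disc\gamma_1$ be obstructing for $F$. If $p\nmid b$, then $b$ is stable at $p$. If $p\,\|\,b$, then $b$ is not stable at $p$.
\end{lemma}

\begin{proof}
If $p\nmid b$, then $\omega(b)_p=k_p\in K_p$, and the claim is clear. Suppose that $p\,\|\,b$ and that $b$ is stable at $p$. Then $\omega(b)_p=k_p\theta(p)$. So both $\Z_p^d$ and $k_p\theta(p)\Z_p^d$ are modules over $\Z_p[\gamma_1]=\cO_F\otimes\Z_p$.

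If $d$ is prime, then $\Q_p^d$ is a line over the unramified field $F\otimes\Q_p$. The two modules differ by a power of $p$, so $\theta(p)\in K_p$, contrary to (H2). If $d$ is composite, then (H3) shows that after scaling, one module has index $p$ in the other. The quotient is an $\cO_F$-module with $p$ elements, so $F$ has a prime ideal of norm $p$. This is again a contradiction.
\end{proof}

\section{Setup for the Density Analysis}\label{sec:sieve}

\subsection{Factoring at a Given Scale}
The \textbf{$P$-rough part} of $n$ is its largest divisor with no prime factor at most $P$.

\begin{lemma}\label{lem:factor}
Let $u\ge2$ and $P\ge2^u$, and let $N$ be large in terms of $P$ and $u$. For all but $O(N/u)$ integers $n\le N$, the $P$-rough part $m$ of $n$ satisfies
\begin{equation}\label{eq:typical}
P^{1/u}\le N/m\le P^u.
\end{equation}
Moreover $\sum1/m\ll u$, where the sum is over the $m$ that satisfy \eqref{eq:typical} and have no prime factor at most $P$.
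\end{lemma}

\begin{proof}
Write $n=bm$. We have
$$
\sum_{n\le N}\log b\le N\sum_{p\le P}\frac{\log p}{p-1}\ll N\log P.
$$
So with $O(N/u)$ exceptions, $b\le P^{u/2}$ and $N/n\le P^{u/2}$. This gives the upper bound in \eqref{eq:typical}. If the lower bound fails, then $b<P^{1/u}$, so $n$ has no prime factor in $(P^{1/u},P]$. By Mertens' theorem such integers have density $O(1/u)$. Finally, the integers with no prime factor at most $P$ form a periodic set of density $O(1/\log P)$, and the last claim follows by partial summation.
\end{proof}

\subsection{Good Scales}
A Siegel zero could make obstructing primes scarce in a given range. We avoid this by choosing the scale, as Maier did in \cite{Maier}. By the Landau--Page theorem \cite[Chapter 14]{Dav}, there is an absolute constant $c_0\in(0,1/2)$ such that the $L$-functions of the primitive quadratic characters of conductor at most $R$ have between them at most one real zero exceeding $1-c_0/\log R$. Call $R\ge3$ \textbf{good} if they have no real zero exceeding $1-c_0/(2\log R)$.

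There are arbitrarily large good numbers. Indeed, if $R$ fails to be good because of a zero $\beta$, define $R'>R$ by $(1-\beta)\log R'=c_0/2$. Then $\beta$ is the only zero allowed by the Landau--Page theorem at $R'$, so $R'$ is good.

\begin{lemma}\label{lem:primes}
Let $R$ be good, and let $F\ne\Q$ be a subfield of $B$ whose discriminant satisfies $|D_F|^{d!}\le R$. For $t\ge R$ we have
$$
\sum_{\substack{R<p\le t\\ p\text{ obstructing for }F}}\frac1p\ \ge\ \frac1{d!}\log\frac{\log t}{\log R}-O(1).
$$
\end{lemma}

\begin{proof}
The root discriminant of a compositum is at most the product of the root discriminants. So every subfield $E$ of the Galois closure of $F$ has $|D_E|\le R$, and degree $n_E\le d!$.

We use two results of Stark \cite[Lemmas 3 and 8]{Stark} for $E\ne\Q$. First, $\zeta_E$ has at most one zero within $1/(4\log|D_E|)$ of $1$, and such a zero is real. Second, a real zero within $1/(4\,n_E!\log|D_E|)$ of $1$ is a zero of the zeta function of a quadratic subfield. As $R$ is good, every nontrivial zero $\rho$ of $\zeta_E$ therefore satisfies
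\begin{equation}\label{eq:zerofree}
|1-\rho|\gg1/\log R.
\end{equation}
This also holds for $E=\Q$.

For $1<\sigma\le2$, the Hadamard product gives
$$
\sum_\rho\operatorname{Re}\frac1{\sigma-\rho}=\frac1{\sigma-1}+\frac{\zeta_E'}{\zeta_E}(\sigma)+O(\log R).
$$
Since $\zeta_E'/\zeta_E(\sigma)<0$, the left side is $O(\log R)$ at $\sigma_0=1+1/\log R$. For $1<\sigma\le\sigma_0$, \eqref{eq:zerofree} gives $|\sigma_0-\rho|\ll|\sigma-\rho|$, and hence
$$
0\le\operatorname{Re}\frac1{\sigma-\rho}\ll\operatorname{Re}\frac1{\sigma_0-\rho}.
$$
Thus $-\zeta_E'/\zeta_E(\sigma)=1/(\sigma-1)+O(\log R)$ in this range.

Let $r_E(p)$ be the number of prime ideals of $E$ of norm $p$. By Mertens' estimates, $\log\zeta_E(1+1/\log s)=\sum_{p\le s}r_E(p)/p+O(1)$ for $s\ge3$. Integrating from $1+1/\log t$ to $\sigma_0$, we obtain
\begin{equation}\label{eq:mertens}
\sum_{R<p\le t}\frac{r_E(p)}p=\log\frac{\log t}{\log R}+O(1).
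\end{equation}

Let $H\subset S_{n_F}$ be the Galois group of $F$. A prime $p>R$ is unramified, and whether it is obstructing depends only on the cycle type of its Frobenius element. Every class function on $S_{n_F}$ is a linear combination of permutation characters. On restriction to $H$, the indicator of the obstructing cycle types becomes a combination of $O(1)$ transitive permutation characters, with coefficients $O(1)$. Each of these has mean one on $H$ and takes the value $r_E(p)$ at Frobenius, for some $E$. So by \eqref{eq:mertens} our sum equals $\varrho\log(\log t/\log R)+O(1)$, where $\varrho$ is the proportion of elements of $H$ of obstructing type.

A transitive group of prime degree contains a full cycle. Any transitive group of degree at least two contains an element without fixed points. Hence $\varrho\ge1/d!$.
\end{proof}

\subsection{The Sieve}

\begin{lemma}\label{lem:sieve}
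Let $R$, $F$, $t$ be as in Lemma \ref{lem:primes}, and let $\Delta$ be a nonzero integer with $\log|\Delta|\le R$. Let $\cP$ be the set of obstructing primes $p\in(R,t]$ with $p\nmid\Delta$. The number of $b\le t$ such that no $p\in\cP$ satisfies $p\,\|\,b$ is
$$
\ll t\left(\frac{\log R}{\log t}\right)^{1/d!}+\frac tR.
$$
\end{lemma}

\begin{proof}
There are $O(t/R)$ integers $b\le t$ divisible by the square of a prime exceeding $R$. The other integers in question have no prime factor in $\cP$. By the upper bound sieve \cite[Theorem 2.2]{HR}, their number is $\ll t\exp(-\sum_{p\in\cP}1/p)$. The primes $p>R$ dividing $\Delta$ have reciprocal sum at most one, so Lemma \ref{lem:primes} completes the proof.
\end{proof}

\subsection{Choice of Parameters}\label{sec:param}
Let $u\ge2$ be large in terms of $\eta$, and put $v=u^{2\,d!+1}$ and $C_1=3\kappa d^2\,d!$. Let $R$ be a good number, large in terms of all the fixed data. Set
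$$
w=R^{1/C_1},\qquad P=R^v,\qquad Y=P^u,\qquad T=\lceil20d\kappa\log Y\rceil .
$$
We always let $N\to\infty$ after these choices. If $m$ satisfies \eqref{eq:typical} and $t=N/m$, then $R^{v/u}\le t\le Y$. The bound in Lemma \ref{lem:sieve} then becomes
\begin{equation}\label{eq:saving}
O\!\left(\frac{N}{mu^2}\right).
\end{equation}
By Lemma \ref{lem:factor}, the sum of \eqref{eq:saving} over all such $P$-rough $m$ is $O(N/u)$.

\section{Density Analysis: Proof of Theorem \ref{thm:thin}}\label{sec:thin}

Take $\eps=(50d\kappa u^3vC_1)^{-1}$, which depends only on $\eta$, $d$ and $\kappa$. Let $E=E_1\cup\dots\cup E_J\subset\Omega_T$, where each $E_i$ is $T$-thin and
$$
J\le e^{\eps T}\le w^{1/(2u^2)}.
$$
Fix $x\in\XX$ and a Hecke sequence $\theta$. All the bounds below are independent of $x$ and $\theta$.

For $n\le N$, let $r$ be its $w^{1/u}$-rough part and $m$ its $P$-rough part. Let $S$ be the set of $n\in\cN\cap[1,N]$ such that
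$$
\pi(x\theta(n))\in E,\qquad w^{1/u^2}\le N/r\le w,\qquad P^{1/u}\le N/m\le Y.
$$
By Lemma \ref{lem:factor}, applied at both scales, the last two conditions remove only $O(N/u)$ integers. It is therefore enough to prove that $\#S\ll N/u$. Colour each $n\in S$ by the least $i$ with $\pi(x\theta(n))\in E_i$. Call $n$ \emph{isolated} if no other element of $S$ has the same colour and the same $r$.

\subsection{The Isolated Integers}
An isolated integer is determined by its colour and by $r\le Nw^{-1/u^2}$. For large $R$, the number of isolated integers is therefore at most
$$
JNw^{-1/u^2}\le Nw^{-1/(2u^2)}\le N/u.
$$

\subsection{The Remaining Integers}
Let $m$ be the $P$-rough part of some element of $S$ that is not isolated. Let $\cB$ be the set of $b$ such that $bm$ lies in $S$ and has $P$-rough part $m$. Then $\cB\subset[1,N/m]\subset[1,Y]$. We claim that $\#\cB$ is bounded by \eqref{eq:saving}.

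Apply \S\ref{sec:setup} with $z=x\theta(m)$ and any $b_*\in\cB$. By (H1), $z\theta(b)=x\theta(bm)$ for $b\in\cB$. In particular $\Gamma g=\pi(z\theta(b_*))\in\Omega_T$. Any two distinct members of $\cB$ of the same colour give an element $\gamma$ as in Lemma \ref{lem:return}. Since $e^{T/2}\ge Y^{10d\kappa}$, Lemma \ref{lem:diag} applies with $M=Y^{4\kappa}$ once $R$ is large. Thus all these elements commute, and each generates a field.

By the choice of $m$, there is such a pair $b,b'$ for which $bm$ and $b'm$ have the same $r$. Then $b=b_0c$ and $b'=b_0'c$, where $c=r/m$, and $b_0,b_0'\le N/r\le w$ are prime to $c$. Let $\gamma_1$ be the element attached to this pair, and let $F=\Q[\gamma_1]\ne\Q$. By the second part of Lemma \ref{lem:return}, $F$ is generated by an algebraic integer whose conjugates have size $O(w^{2\kappa})$. Hence, for large $R$,
$$
|D_F|\le w^{3\kappa d^2},\qquad\text{that is,}\qquad|D_F|^{d!}\le R.
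$$
Put $\Delta=Qb_*\disc\gamma_1$. By \eqref{eq:return} we have $\log|\Delta|\ll\log(QY)$, so $\log|\Delta|\le R$ for large $R$. Let $\cP$ be the set of primes in Lemma \ref{lem:sieve}, with $t=N/m$.

Suppose that $b,b'\in\cB$ have the same colour. Then $\gamma\omega(b')K=\omega(b)K$ for some $\gamma$ commuting with $\gamma_1$. So $b$ and $b'$ are stable at exactly the same primes. This leaves two kinds of colour classes.

\smallskip
\textbf{1. The class is unstable at some $p\in\cP$.} By Lemma \ref{lem:stable}, all its members are divisible by $p>R$. These classes contain at most $JN/(mR)\le N/(mu^2)$ elements in total.

\smallskip
\textbf{2. The class is stable at every $p\in\cP$.} By Lemma \ref{lem:stable}, no member is exactly divisible by a prime of $\cP$. By Lemma \ref{lem:sieve}, the total size of these classes is bounded by \eqref{eq:saving}.

\smallskip
This proves the claim.

\subsection{Combining the Bounds}
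Summing over $m$ as in \S\ref{sec:param}, and adding the isolated integers, we get $\#S\ll N/u$. Hence $\dens(E)\ll1/u$, which is at most $\eta$ for large $u$. Since good numbers $R$ are unbounded, so are the resulting values of $T$. \qed

\section{Density Analysis: Proof of Theorem \ref{thm:closed}}\label{sec:closed}

Choose a compact set $\Omega$ whose interior $\Omega^\circ$ contains the given subset of $Z(\gamma_0,\delta)$. We use the parameters of \S\ref{sec:param}, with $R$ also large in terms of $\gamma_0$. For $\iota>0$ small in terms of $\Omega$ and $Y$, consider the open set
$$
E=\Omega^\circ\cap\{\Gamma h:\ \|h^{-1}\gamma_0h-\delta\|<\iota\}.
$$
Fix $x$ and $\theta$, and let $m\in\cN$ be $P$-rough and satisfy \eqref{eq:typical}. Let $\cB$ be the set of $b\in\cN\cap[1,N/m]$ with no prime factor exceeding $P$ such that $\pi(x\theta(bm))\in E$. Suppose that $\cB$ is nonempty, and apply \S\ref{sec:setup} with $z=x\theta(m)$ and some $b_*\in\cB$. Note that $\Gamma g\in\Omega$.

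For each $b\in\cB$ there are $\beta\in\bG(\Q)$, $h\in G$ and $k'\in K$ such that
$$
\beta\,(g,\omega(b))=(h,k'),\qquad\|h^{-1}\gamma_0h-\delta\|<\iota .
$$
The element $\gamma(b)=\beta^{-1}\gamma_0\beta$ of $B$ therefore satisfies
\begin{equation}\label{eq:conj}
\|g^{-1}\gamma(b)g-\delta\|<\iota,\qquad\omega(b)^{-1}\gamma(b)\,\omega(b)\in\widehat\cO .
\end{equation}
The second relation shows that $j_b\gamma(b)\in\cO$, where $j_b=\hgt(\omega(b))\le Y^{2\kappa}$. In particular $\gamma_1=\gamma(b_*)$ lies in $\cO$. Now $g^{-1}j_b(\gamma(b)-\gamma_1)g$ is an element of $\cO_{\Gamma g}$ of norm at most $2\iota Y^{2\kappa}$. It vanishes by \eqref{eq:lattice} and the choice of $\iota$.

So $\gamma(b)=\gamma_1$ for all $b\in\cB$, and \eqref{eq:conj} says that every $b\in\cB$ is stable at every prime. By Lemma \ref{lem:stable}, no $b\in\cB$ is exactly divisible by an obstructing prime $p\nmid Qb_*\disc\gamma_0$. The field $\Q[\gamma_1]$ is isomorphic to $\Q[\gamma_0]$, so Lemma \ref{lem:sieve} applies for large $R$. It bounds $\#\cB$ by \eqref{eq:saving}. Summing over $m$ and using Lemma \ref{lem:factor}, we obtain $\dens(E)\ll1/u$. \qed

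\appendix

\section{Proofs of Corollaries \ref{cor:orbits} and \ref{cor:forms}}\label{app:A}

\begin{proof}[Proof of Corollary \ref{cor:orbits}]
The closure of $xA$ in $\XX$ is compact, so it supports an $A$-invariant probability measure $\nu$. Then $\nu_n$ is the invariant probability measure on $Y_n$. Fix $f_0\in C_c(X)$ with $\int f_0\,dm_X=1$, and a sequence $f_1,f_2,\dots$ that is uniformly dense in $C_c(X)$. Apply Theorem \ref{thm:main} to each $f_i-(\int f_i\,dm_X)f_0$. A diagonal argument gives a set $\cN'$ of relative density one along which the $\nu_n$-integrals of all these functions tend to zero. Any weak limit $\mu$ along $\cN'$ therefore equals $(\int f_0\,d\mu)\,m_X$. If $X$ is compact, then $\mu$ has mass one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
Let $\Lambda=\{(\ell_1(v),\dots,\ell_d(v)):v\in\Z^d\}$. If the orbit $\Lambda A$ is unbounded, then $\inf_{v\ne0}|\ell_1(v)\cdots\ell_d(v)|=0$ by Mahler's criterion. Replacing $v$ by $nv$, we see that the conclusion holds for every $n$.

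Otherwise take $x$ and $\theta$ as in Remark \ref{rem:lattices}, with $Q=1$ and exponents $(1,0,\dots,0)$. Let $\nu$ be an $A$-invariant probability measure on the compact closure of $xA$. If the conclusion fails for $n$, then $\nu_n$ is supported on the set of unimodular lattices in which every nonzero vector has coordinate product at least $\eps$ in absolute value. This set is compact. Since $X$ is not compact, there is $f\in C_c(X)$ of mean zero that equals one on it, and $f$ depends only on $d$ and $\eps$. Theorem \ref{thm:main} applied to $f$ gives the result.
\end{proof}

\section{The Exceptional Set}\label{app:B}

Let $x=\bG(\Q)(g,1)$, where $g^{-1}Fg$ is diagonal for a totally real subfield $F\subset B$ of degree $d$. Then $\pi(x)A$ is periodic. For each large prime $p$ that splits completely in $F$, we have
$$
(F\otimes\Q_p)\cap\cO_p=\cO_F\otimes\Z_p\cong\Z_p^d.
$$
For these primes let $\theta(p^k)$ be the image of $(p^k,1,\dots,1)\in(F\otimes\Q_p)^\times$. For the other primes $p\nmid Q$ let $\theta(p^k)=\diag(p^k,1,\dots,1)$. This defines a Hecke sequence.

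If $n$ is a product of the split primes above, then $\theta(n)$ comes from an idele of $F$. The order $F\cap\cO$ has a finite Picard group, so the corresponding orbits $Y_n$ belong to a fixed finite collection. There are $\gg_F N/\log N$ such $n\le N$ for large $N$. The set of density one in Corollary \ref{cor:orbits} therefore cannot be replaced by a set with $O(N^{1-c})$ exceptions up to $N$, for any $c>0$.

\end{document}
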